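# The Smith–Sogge conjecture on spectral clusters for manifolds with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp $L^2\to L^s$ spectral cluster bounds conjectured by Smith and Sogge for compact manifolds with boundary. The result holds in every dimension $n\ge3$, for Dirichlet and Neumann conditions, and includes the critical exponent. No convexity is assumed.

## 1. Introduction

Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $n\ge3$ with smooth boundary. Let $\Delta$ be the Dirichlet or Neumann Laplacian, and let $\Pi_\lambda$ be the spectral projection of $\sqrt{-\Delta}$ onto $[\lambda,\lambda+1]$. Throughout,
$$q=\frac{6n+4}{3n-4}.$$

**Theorem 1.** For $\lambda\ge1$,
$$\|\Pi_\lambda\|_{L^2\to L^s}\le C\begin{cases}\lambda^{(\frac23+\frac{n-2}2)(\frac12-\frac1s)},&2\le s\le q,\\ \lambda^{n(\frac12-\frac1s)-\frac12},&q\le s\le\infty.\end{cases}$$

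These are the estimates (1.8)–(1.9) left open by Smith and Sogge [SS2]. The first is attained by whispering gallery modes in the ball. The second cannot be improved on any manifold.

**Previous results.** Sogge [So] found the sharp bounds on closed manifolds. They persist for strictly concave boundaries with Dirichlet conditions [G, SS1], but Grieser [G] showed that they fail in the disc. Smith and Sogge [SS2] settled dimension two. In higher dimensions they proved the second bound for $s\ge5$ if $n=3$, and for $s\ge4$ if $n\ge4$. To my knowledge these have remained the best ranges for general boundaries. The results for Lipschitz metrics in [KST] require $s>(6n-2)/(n-1)$. Theorem 1 supplies all remaining exponents.

**Corollary 2.** For every $n\ge3$ and $\lambda\ge1$,
$$\|(\Delta+(\lambda+i)^2)^{-1}\|_{L^{2n/(n+2)}\to L^{2n/(n-2)}}\le C.$$

Cuenin [C] proved this for $n=3,4$ and noted that the conjecture would give it in general. His theorem says that, on a closed manifold with Lipschitz metric, the cluster bound $O(\lambda^{1/2})$ in $L^{2n/(n-2)}$ implies this resolvent bound. Since $q<2n/(n-2)$, Theorem 1 for both boundary conditions gives that hypothesis on the double of $M$. Restricting to odd or even functions proves the corollary.

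**Method.** Our plan resembles the one used by Shao and Yao [SY] for the resolvent. A short-range part is controlled by boundaryless oscillatory integral estimates. A long-range part is cut into thin spectral windows and handled through $L^2$. Here the windows are groups of whispering gallery modes, and decoupling recombines them (§6). An induction on scales removes any assumption on the second fundamental form (§3).

## 2. Tools and the local problem

Put
$$d=n-2,\qquad p=\tfrac{2(n+1)}{n-1},\qquad \delta=n(\tfrac12-\tfrac1q)-\tfrac12,\qquad \gamma=(n+1)(\tfrac12-\tfrac1q)-1=\tfrac1{3n+2}.$$
Then $p<q<2n/(n-2)$. Unmarked norms are $L^2$ norms, and *negligible* means $O(h^\infty)$. The function $\chi$ is a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

We use standard semiclassical calculus [Z], Airy asymptotics [O], and the following theorems.

**(T1)** [KTZ] Let $w$ be microlocalized in a compact subset of $T^*\mathbb R^n$. Suppose that there the fibres $\{\mathfrak p(X,\cdot)=0\}$ of a real symbol $\mathfrak p$ are regular level sets with definite second fundamental form. Then, for $p\le s\le\infty$,
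$$\|w\|_s\lesssim h^{\frac12-n(\frac12-\frac1s)}(\|w\|+h^{-1}\|\mathfrak p^ww\|).$$

**(T2)** [BD] Let $f_\nu$ on $\mathbb R^m$ have Fourier supports in $O(K^{-2})$-neighbourhoods of boundedly overlapping $K^{-1}$-caps of a truncated elliptic paraboloid. Then, for $2\le s\le\frac{2(m+1)}{m-1}$,
$$\Big\|\sum f_\nu\Big\|_s\lesssim_\epsilon K^\epsilon\Big(\sum\|f_\nu\|_s^2\Big)^{1/2}.$$

**(T3)** [M; H, §21.4] Let $\{f=0\}$ and $\{g=0\}$ meet transversally at a point of a symplectic manifold where $\{f,g\}=0$, $\{f,\{f,g\}\}\ne0$ and $\{g,\{g,f\}\}\ne0$. In suitable symplectic coordinates centred there, they become $Y=0$ and $H^2+Y+\tau=0$. Here $H$ is dual to $Y$, and $\tau$ is another momentum variable.

### The local problem

Write $X=(y,z)\in\mathbb R_+\times\mathbb R^{n-1}$, with dual variables $(\eta,\zeta)$. Let $Q(y,z,\zeta)$ be real and bounded with all derivatives, and set
$$P=h^2D_y^2+Q^w,\qquad\|u\|_P=\|u\|+h^{-1}\|Pu\|.$$
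Quantization is in $z$. We always assume that $u\in H^2(\mathbb R_+;L^2)$ satisfies $u|_{y=0}=0$ or $\partial_yu|_{y=0}=0$.

For $a\in C_c^\infty$ in $(y,z,\zeta)$, we seek
$$\|a^wu\|_q\le Ch^{-\delta}\|u\|_P.\tag{2.1}$$
Sobolev's inequality gives $\|w\|_q\lesssim h^{-\delta-1/2}\|w\|_{H_h^1}$, so errors that are $O(h)$ in $H^1_h$ are harmless.

A *product cutoff* is a function of $y$, constant near $0$, times a function of $(z,\zeta)$. Such cutoffs preserve the boundary condition. If $a,\tilde a$ are product cutoffs with $\tilde a=1$ near $\operatorname{supp}a$, commutation gives
$$\|a^wu\|_P\lesssim\|\tilde a^wu\|+h^{-1}\|\tilde a^wPu\|+O(h^\infty)\|u\|_P.\tag{2.2}$$
The constant in the main terms depends only on $Q$ near $\operatorname{supp}\tilde a$. Where $Q>0$, the identity $\langle Pw,w\rangle=\|hD_yw\|^2+\langle Q^ww,w\rangle$ shows that $u$ is $O(h)\|u\|_P$ in $H^1_h$.

The case $s=\infty$ of Theorem 1 is in [SS2], and $s=2$ is trivial. By interpolation it suffices to treat $s=q$. Put $h=1/\lambda$. In boundary normal coordinates, $-h^2\Delta-1$ equals $P$ with $Q=|\zeta|_g^2-1$, up to an operator that is $O(h):H^1_h\to L^2$. Large $\zeta$ is elliptic, and the interior is covered by (T1). So it suffices to prove (2.1) near each point over the boundary.

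**Proposition 3.** Let $(Q,a)$ range over a bounded family of symbols, with $a$ supported in a fixed compact set. Suppose that near this set $\eta^2+Q$ satisfies the curvature condition of (T1) uniformly. If
$$|y|+|Q|+|\partial_yQ|\ge c>0\quad\text{on }\operatorname{supp}a,$$
then (2.1) holds uniformly.

We prove this in §§4–6. First we deduce Theorem 1 from it.

## 3. Degenerate glancing points

Fix a point where $y=Q=0$. Write $z=(t,x)$ and $\zeta=(\tau,\xi)$, with $x,\xi\in\mathbb R^d$. Choose coordinates so that at this point the metric is Euclidean and $\zeta=(1,0)$.

**Rescaling.** Let $(t,x_0(t),\tau_0(t),\xi_0(t))$ be a null bicharacteristic of $Q|_{y=0}$. Remove from $u$ the factor $e^{iS/h}$, where
$$S=\int(\tau_0+\xi_0\cdot\dot x_0)\,dt+\xi_0(t)\cdot(x-x_0(t)).$$
Then use the variables $(t-t_0)/T$, $(x-x_0(t))/(T\theta)$ and $y/(T\theta)$.

The boundary condition is unchanged. The operator $\theta^{-2}P$ takes the same form as $P$, with parameter $\tilde h=h/(T\theta^2)$, up to a microlocal error $O(\tilde h^2)$. In the old variables, (2.1) for the new problem bounds the $L^q$ norm by
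$$Ch^{-\delta}\theta^\gamma T^{-1/2}\big(\|u\|+Th^{-1}\|Pu\|\big).\tag{3.1}$$
A composition of two rescalings is a rescaling, and the parameters multiply.

Suppose that $T,\theta\le\varepsilon$ and that the curve stays within $O(\varepsilon)$ of the chosen point. In the Taylor expansion of $Q$, Hamilton's equations cancel the terms linear in the new $x,\xi$. The new symbol is therefore
$$\tilde Q=2\tau+|\xi|^2+yk(t)+O(\varepsilon)\tag{3.2}$$
in every $C^j$ on bounded sets. Here $k(t)$ is $T/\theta$ times the value of $\partial_yQ$ on the curve at time $t_0+Tt$. We cut off $\tilde Q$ near the boundary of $[-10,10]^{2n-1}$.

Fix an integer $m>2/\gamma$. Call the rescaling *admissible* if $T^m\le\theta$ and $|k|\le1$ on $[-10,10]$. Then $k^{(j)}=O(T^{j+1}/\theta)=O(\varepsilon)$ for $j\ge m$. Hence admissible symbols form a bounded family, and $k=k_0+O(\varepsilon)$ for a polynomial $k_0$ of degree less than $m$.

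**Children.** We will choose $B$ large, and then $\varepsilon$ small depending on $B$. For an admissible symbol, choose intervals $I$ of length $c\ell$ as follows, where $c$ is a small fixed constant.

- If $|k|\le1/B$ on $[-10,10]$, put $\ell=B^{-1/m}$ and cover $[-1,1]$.
- Otherwise put $\ell=B^{-2}$, and centre the intervals at the real parts of the roots of $k_0$. On $[-1,1]$, outside their middle halves, $|k|\ge c_B>0$.

There are $O(B^{1/m})$ intervals. A *child* is a rescaling with parameters $(\ell,1/B)$, based at the centre $t_I$ of some $I$, along a null bicharacteristic passing near $[-1,1]^{2n-1}$. Its function $k$ is $B\ell(k(t_I+\ell t)+O(\varepsilon))$, so it is admissible.

Start from $(T,\theta)=(\varepsilon^2,\varepsilon)$ and take all descendants. Their scales decrease geometrically, so their curves stay within $O(\varepsilon)$ of the chosen point.

Fix a product cutoff $a$ supported in $[-1,1]^{2n-1}$ and equal to $1$ on half this box. Let $N$ be the best constant in (2.1) over the whole family and all $h\in[h_*,1]$. It is finite by Sobolev's inequality. We must bound it independently of $h_*$.

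**The recursion.** For $h\ge h_B$, Sobolev's inequality gives a constant $C_B$. So assume that $h$ is small in terms of $B$. With cutoffs $\psi_I$ subordinate to the intervals, put
$$A_I=\chi\big(B^2(2hD_t+|hD_x|^2)/c\big)\,\chi\big(By/(c\ell)\big)\,\psi_I(t)\,a^w.$$
By (3.2) and Proposition 3, the operator $a^w-\sum A_I$ satisfies (2.1) with a constant $C_B$.

Split $A_I$ into $\xi$-caps of size $c/B$, and apply (T2) in $z$ for each $y$. This is allowed because $q<2n/(n-2)$. For the cap centred at $\xi_\nu$, split further by a partition of unity of scale $c\ell/B$ in $x-t\xi_\nu$. The resulting pieces $A_\alpha$ satisfy
$$\|A_Iu\|_q\lesssim B^{\gamma/4}\Big(\sum_\alpha\|A_\alpha u\|_q^2\Big)^{1/2}$$
up to negligible errors. Each $A_\alpha$ is bounded on $L^q$ independently of $B$, and is microsupported in the half box of a child. By (2.2) and (3.1),
$$\|A_\alpha u\|_q\lesssim Nh^{-\delta}B^{-\gamma}\big(\ell^{-1/2}\|\tilde a_\alpha^wu\|+h^{-1}\|\tilde a_\alpha^wPu\|\big)+O_B(h^{1-\delta})(1+N)\|u\|_P.$$
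The symbols $\tilde a_\alpha$ have boundedly overlapping supports in $\{|t-t_I|\lesssim\ell\}$.

Take a bounded increasing function $\phi(t)$ with $\phi'\approx1/\ell$ on that set. The commutator $(i/h)[P,\phi]$ has symbol $\phi'\partial_\tau\tilde Q\approx\phi'$. Its quadratic form on a localization of $u$ is $O(\|u\|_P^2)$. Gårding's inequality gives
$$\sum_\alpha\|\tilde a_\alpha^wu\|^2\lesssim\ell\|u\|_P^2,\qquad\sum_\alpha\|\tilde a_\alpha^wPu\|^2\lesssim\|Pu\|^2.$$
Summing over $I$, we obtain
$$N\le C_B+\big(CB^{1/m-3\gamma/4}+\tfrac14\big)N,$$
with $C$ independent of $B$. For large $B$ this gives $N\le2C_B$. Applied to the first rescaling, it proves (2.1) near the chosen point. Thus Proposition 3 implies Theorem 1.

## 4. Reduction of Proposition 3 to a model

### 4.1. Uniformity and transversal points

Suppose that the estimate fails along a sequence. After passing to a subsequence, $Q_j\to Q_*$ on the relevant compact set, with $\|Q_j-Q_*\|_{C^j}\le2^{-j^2}$. These symbols lie on the smooth curve
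$$Q(s)=Q_*+\sum_j\chi(10(2^js-1))(Q_j-Q_*).$$
It therefore suffices to work near one point, uniformly in a small smooth parameter $s$.

Interior and elliptic points were treated in §2. If $y=0$ and $Q<0$, localize and put $u_\pm=\frac12\big(u\pm((-Q)^{-1/2})^whD_yu\big)$. Then $(hD_y\mp(\sqrt{-Q})^w)u_\pm=O(h)\|u\|_P$. The energy estimate for these first-order equations extends $u_\pm$ to quasimodes across $y=0$, and (T1) applies.

There remains a point with $y=Q=0$ and $\partial_yQ\ne0$. We call it the *base point*.

### 4.2. The canonical transformation

By (T3), a canonical map $\mathcal K$ takes $y=0$ to $Y=0$, and $\eta^2+Q=0$ to $p_0:=H^2+Y+\tau=0$. From now on $\Theta=(\tau,\xi)$ denotes the tangential momenta of the model.

We can choose $\mathcal K$ smoothly in $s$. To see this, apply (T3) with $s$ as an extra position variable, with dual variable $s^*$. The vector $\partial_{s^*}$ is tangent to the glancing set $\{Y=H=\tau=0\}$. It is not in the radical of the symplectic form there, because $\partial_\zeta Q\ne0$. So some model coordinate $x_*$, outside the pairs containing $Y$ and $\tau$, has $\partial_{s^*}x_*\ne0$. Restrict to $\{x_*=0,\ s=\text{const}\}$ and discard the pair containing $x_*$. This gives the required family.

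We have $Y=ey$. Comparing double Poisson brackets shows that $e$ has the sign of $\partial_yQ$. Thus $y>0$ corresponds to $\mathbb H=\{Y>0\}$ in the *gliding* case $\partial_yQ>0$, and to $\mathbb H=\{Y<0\}$ in the *diffractive* case.

On $y=0$, $\mathcal K$ induces a tangential canonical map, and $\tau$ is a nonzero multiple of $Q$. Hence $d\tau\ne0$ on the tangential cotangent fibre. After a linear symplectic change in the other model variables, $\Theta$ is a coordinate system on that fibre. Also $\partial_\eta H\ne0$. So $\mathcal K$ has a generating function $\Phi(X,H,\Theta)$ with
$$\Phi_H=y\,e(X,H,\Theta),\qquad\det\Phi_{z\Theta}\ne0.\tag{4.1}$$

We consider operators
$$\mathcal FV(X)=(2\pi h)^{-n/2}\int e^{i\Phi/h}\,b\,\hat V(H,\Theta)\,dH\,d\Theta,$$
where $b$ is supported in a small $\varepsilon_0$-neighbourhood of the base point. Regard $\mathcal F$ as an operator-valued kernel in $(y,Y)$. Unless $Y/(ey)$ is positive and comparable to $1$, integration by parts in $H$ gives
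$$\|\mathcal F(y,Y)\|_{L^2\to L^2}\lesssim_Nh^{-1}\langle(|y|+|Y|)/h\rangle^{-N}.\tag{4.2}$$
This has two consequences for $\mathcal F$, $hD\mathcal F$ and $\mathcal F^*$.

- They are bounded for the weights $\langle y/h\rangle^{-j}$ and $\langle Y/h\rangle^{-j}$.
- If the input vanishes on the interior side, the $L^2$ norm of the output on the interior side is bounded by any such weighted norm of the input.

### 4.3. Transferring the boundary condition

Let $P_0=h^2D_Y^2+Y+\tau$, and normalize $\|u\|_P=1$.

**Lemma 4.** There are an operator $\mathcal F$ as above and a function $v$ on $\mathbb H$ with the following properties. The function $v$ satisfies the same boundary condition as $u$. It is supported in $|Y|<1$, $|\Theta|\le\varepsilon_0$, and $\|v\|+h^{-1}\|P_0v\|\lesssim1$. If $V\in H^2(\mathbb R;L^2)$ is any extension of $v$ with
$$\|\langle Y/h\rangle^{-1}V\|+h^{-1}\|\langle Y/h\rangle^{-1}P_0V\|\lesssim1,\tag{4.3}$$
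and $a$ is supported close to the base point, then $a^wu=a^w\mathcal FV+O(h)$ in $H^1_h(y>0)$.

*Proof.* Let $\tilde u$ be the odd (Dirichlet) or even (Neumann) extension of $u$. Then $P\tilde u=f_1+f_2$, where $\|f_1\|\lesssim h$, $f_2=0$ for $y>0$, and $\|\langle y/h\rangle^{-1}f_2\|\lesssim h$.

Let $\mathcal G$ be the adjoint of an operator as above, with a real amplitude $b_1$ that is nonzero at the base point. By Egorov's theorem, $P_0\mathcal G=\mathcal G'P+O(h)$ with $\mathcal G'$ of the same type. By (4.2), $\mathcal G\tilde u$ satisfies (4.3), and $P_0\mathcal G\tilde u=O(h)$ on $\mathbb H$.

Write $\Phi=\Phi|_{y=0}+y\eta$. The first term is independent of $H$, and $\partial_H\eta=e$, so we may integrate in $\eta$ instead of $H$. The Fourier transform of $\mathcal G\tilde u|_{Y=0}$ is
$$\mathcal T_\beta\tilde u=(2\pi h)^{-(n+1)/2}\int e^{-i(\Phi|_{y=0}+y\eta)/h}\beta\,\tilde u\,dy\,dz\,d\eta,\qquad\beta=b_1/|e|.$$
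That of $hD_Y\mathcal G\tilde u|_{Y=0}$ is $\mathcal T_{H\beta}\tilde u$. For every amplitude, $\|\mathcal T_\beta w\|\lesssim h^{-1/2}\|\langle y/h\rangle^{-N}w\|$.

Choose $b_1$ so that $\beta$ is even in $y$ and in $\eta$. In the Dirichlet case, $\mathcal T_\beta\tilde u=0$ by parity.

For the Neumann case, evaluate $Q$ at $\zeta=\Phi_z|_{y=0}$. At $y=0$ the equations $\eta^2+Q=0$ and $H^2+\tau=0$ are equivalent. Hence the even part in $\eta$ of $H|_{y=0}$ vanishes on the regular hypersurface $\eta^2+Q=0$. It follows that
$$H=H_0(z,\eta,\Theta)+yH_1+(\eta^2+Q)H_2,$$
with $H_0$ odd in $\eta$. In $\mathcal T_{H\beta}\tilde u$, the first term contributes zero by parity. The second contributes $O(h^{1/2})$. The third contributes $\mathcal T_{H_2\beta}P\tilde u+O(h^{1/2})=O(h^{1/2})$.

Thus $g=hD_Y\mathcal G\tilde u|_{Y=0}$ is $O(h^{1/2})$. Subtract $i(Y/h)\chi(Y/h)g$ from $\mathcal G\tilde u$. This correction and its image under $P_0$ are both $O(h)$.

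In either case, cutting off to $|Y|<1$ makes a negligible change. Call the result $v_1$, and put $v=v_1|_{\mathbb H}$.

Choose $\mathcal F$ with $\mathcal F\mathcal G=I$ microlocally near the base point. Then $P$ is elliptic on the microsupport of $a^w(1-\mathcal F\mathcal G)$. Its parametrix there has kernel decaying rapidly in $(y-y')/h$. By the bounds on $f_1$ and $f_2$, we get $a^wu=a^w\mathcal Fv_1+O(h)$ in $H^1_h(y>0)$.

Finally, $Z=v_1-V$ vanishes on $\mathbb H$. On the other side put $s=|Y|/h$. Then $(-\partial_s^2+\tau)Z=E$ with $\|\langle s\rangle^{-2}E\|\lesssim h$. We claim that
$$\|\langle s\rangle^{-5}Z\|\lesssim\|\langle s\rangle^{-2}E\|$$
uniformly in $\tau$. For $\tau\le0$ this follows from Duhamel's formula. For $\tau=\mu^2>0$, the function $Z_1=(\partial_s+\mu)Z$ is in $L^2$ and vanishes at $0$. Therefore
$$Z_1(s)=-\int_0^se^{\mu(s-s')}E\,ds'=\int_s^\infty e^{\mu(s-s')}E\,ds'.$$
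Use the first formula when $\mu s\le1$ and the second otherwise. This gives $|Z_1(s)|\lesssim\langle s\rangle^{5/2}\|\langle\cdot\rangle^{-2}E\|_{L^2(ds)}$. The claim follows from $|Z(s)|\le\int_0^s|Z_1|$.

By (4.2), $\mathcal FZ=O(h)$ in $H^1_h(y>0)$. ∎

## 5. Free waves and diffractive points

**Lemma 5.** Let $\hat V=e^{i(H^3/3+H\tau)/h}f$ be supported in $|H|\lesssim\sigma$, and put
$$[V]=\|f\|^{1/2}\|\partial_Hf\|^{1/2}=\|V\|^{1/2}(h^{-1}\|P_0V\|)^{1/2}.$$
Then, for some $c>0$,
$$\|\mathcal FV\|_p\lesssim h^{-1/p}[V],\qquad\|\mathcal FV\|_\infty\lesssim h^{-\frac{n-1}2}\sigma^{1/2}[V],\qquad\|\mathcal FV\|_q\lesssim h^{-\delta}\sigma^c[V].$$

*Proof.* Write $f=\int e^{-isH}g_s(\Theta)\,ds$, where $\int\|g_s\|\,ds\lesssim[V]$. After inserting $\chi(H)$, the term with parameter $s$ is an $O(h)$ quasimode of $P_0-hs$. On the relevant set, $p_0\circ\mathcal K-hs$ is either elliptic or satisfies (T1). This proves the first bound.

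For the second, insert $\chi(H/C\sigma)$ instead. The mixed $(H,\tau)$ derivative of the total phase is $1+O(\varepsilon_0)$. By Hörmander's $L^2$ estimate for oscillatory integrals, the $H$-integral has $L^2(d\Theta)$ norm $O((h\sigma)^{1/2})$. Now apply Cauchy–Schwarz. The third bound follows by interpolation. ∎

**The diffractive case.** Here $\mathbb H=\{Y<0\}$. We construct an extension $V$ for each $\Theta$, normalizing $\|v(\cdot,\Theta)\|+h^{-1}\|P_0v(\cdot,\Theta)\|=1$. The bounds are then square-integrated in $\Theta$.

Put $\ell=h^{2/3}$ and $r=Y+\tau$. If $\tau\le0$, continue $v$ to $Y>0$ as a solution of the homogeneous equation. For either sign of $\tau$, Duhamel's formula from $Y=-1$ and the bounds for $\mathrm{Ai}$ and $\mathrm{Bi}$ give
$$|v|\lesssim(|r|+\ell)^{-1/4},\qquad|hD_Yv|\lesssim(|r|+\ell)^{1/4}\qquad(r\le2\ell).\tag{5.1}$$
Split $v$ smoothly into dyadic pieces $V_\sigma$, on which $-r\approx\sigma^2\gtrsim\ell$, and a last piece $w$. The piece $w$ is supported in $r\ge-2\ell$ and equals $v$ for $r\ge-\ell$. By (5.1),
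$$\|V_\sigma\|+\sigma^{-1}\|hD_YV_\sigma\|\lesssim\sigma^{1/2},\qquad\|P_0V_\sigma\|\lesssim h\sigma^{-1/2}.\tag{5.2}$$

If $\tau\le0$, cut off $w$ in $\ell\le r\le2\ell$. The result satisfies (5.2) with $\sigma=h^{1/3}$.

If $\tau>0$, then $w$ satisfies the boundary condition and $\|P_0w\|\lesssim h^{5/6}$. Pair $P_0w$ with $w$, and use (5.1) where $r\le\ell$. This gives
$$\|hD_Yw\|^2+\ell\|w\|^2\lesssim h+h^{5/6}\|w\|.$$
So $\|w\|\lesssim h^{1/6}$ and $\|hD_Yw\|\lesssim h^{1/2}$. Reflect $w$ across $Y=0$ and cut off in $\ell\le Y\le2\ell$. The result again satisfies (5.2) with $\sigma=h^{1/3}$.

The sum $V$ of the pieces extends $v$. It satisfies (4.3), because the new cutoff errors are $O(h^{5/6})$ and lie in $Y\ge\ell$, while the reflection error is $2Y$ times the reflected function.

Split each $V_\sigma$ into $|H|\lesssim\sigma$ and dyadic parts $|H|\approx\sigma'\ge\sigma$. By (5.2), each part has $[\,\cdot\,]\lesssim(\sigma/\sigma')^{1/2}$. Lemma 5 gives
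$$\|\mathcal FV\|_q\lesssim h^{-\delta}\sum_{\sigma\le\sigma'\lesssim1}(\sigma')^c(\sigma/\sigma')^{1/2}\lesssim h^{-\delta}.$$
With Lemma 4, this proves (2.1) at diffractive points.

## 6. Gliding points

Now $\mathbb H=\{Y>0\}$ and $e>0$. Let $-\tau_k$ be the eigenvalues of $h^2D_Y^2+Y$ with our boundary condition. Thus $h^{-2/3}\tau_k$ runs through the zeros of $\mathrm{Ai}$ or $\mathrm{Ai}'$. The normalized eigenfunctions are
$$e_k(Y)=\frac{\mu_k^{1/2}}{2\pi h}\int e^{i(H^3/3+H(Y+\tau_k))/h}\,dH,\qquad\mu_k\approx h|\tau_k|^{-1/2}.$$
Put $\mu=\sum\mu_k\delta_{\tau_k}$. It is supported in $-\tau\gtrsim h^{2/3}$, and
$$\mu(J)\lesssim|J|+h/\theta\qquad\text{for intervals }J\subset\{|\tau|\ge\theta^2\}.\tag{6.1}$$

**Proposition 6.** Let $\Psi=\Phi+H^3/3+H\tau$ and
$$Wf(X)=h^{-n/2}\int e^{i\Psi/h}\,b\,f(\tau,\xi)\,dH\,d\mu(\tau)\,d\xi.$$
Then $\|Wf\|_{L^q(y>0)}\lesssim h^{-\delta}\|f\|_{L^2(d\mu\,d\xi)}$. The bound is uniform when $\Phi$ and $b$ are translated in $\tau$ by $E=O(\varepsilon_0)$.

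To deduce (2.1), expand $v=\sum e_kv_k$. Then $\sum\|\langle(\tau-\tau_k)/h\rangle\hat v_k\|^2\lesssim1$. The modes with $|\tau_k|>2\varepsilon_0$ have total norm $O(h)$. We extend their sum by reflection, and it is harmless.

Extend the other modes by the formula for $e_k$, cut off in $-2\le Y\le-1$. Airy asymptotics give $\sum(|e_k|^2+|he_k'|^2)\lesssim1/h$ for these modes, so (4.3) holds by Cauchy–Schwarz. By (4.2), the cutoff has a negligible effect on $\mathcal FV$.

Up to a constant, their contribution to $\mathcal FV$ is $h^{-1/2}\int W_Ef_E\,dE$. Here $W_E$ is the translated operator and $f_E(\tau_k,\xi)=\mu_k^{-1/2}\hat v_k(\tau_k+E,\xi)$. Since $\int\|f_E\|\,dE\lesssim h^{1/2}$, (2.1) follows. It remains to prove Proposition 6.

### 6.1. Geometry and dyadic pieces

Choose linear coordinates $z=(t,x)$ with $\partial_\zeta Q$ parallel to the $t$-axis at the base point. Put $\phi_0(z,\xi)=\Phi|_{y=\tau=0}$. For $E=0$ we have $Q(0,z,\nabla_z\phi_0)=0$. Differentiating this twice in $\xi$ shows that, at the base point,
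$$\partial_t\nabla_\xi\phi_0=0,\qquad\det\partial_x\nabla_\xi\phi_0\ne0,\qquad\partial_t\nabla_\xi^2\phi_0\text{ is definite}.\tag{6.2}$$
Also $\Phi_\tau=0$ there. These statements hold up to $O(\varepsilon_0)$ on the support of $b$, for all the translates.

Let $\tau(X,H,\xi)$ solve $\Psi_H=H^2+ye+\tau=0$, and put
$$\Gamma(X,H,\xi)=\Phi_X(X,H,\tau(X,H,\xi),\xi).$$
Then $\Gamma(X,\cdot)$ parametrizes a fibre of $\{p_0\circ\mathcal K=E\}$, so it has definite second fundamental form.

Fix a small constant $c_0$, and take $\varepsilon_0$ much smaller. Telescope $\chi(H/\sigma)\chi(\tau/(c_0\sigma))$ over dyadic $\sigma\ge h^{1/3}$. This splits $W$ into pieces with amplitudes $b\chi_1(H)\chi_2(\tau)$, of the following types.

- **(0)** $\sigma\approx h^{1/3}$ and $|H|,|\tau|\lesssim\sigma$.
- **(I)** $\sigma/2\le\pm H\le2\sigma$ and $\sigma^2/100\le|\tau|\le2c_0\sigma$.
- **(I′)** $\sigma/2\le\pm H\le2\sigma$ and $|\tau|\le\sigma^2/50$.
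- **(II)** $|H|\le\sigma$ and $|\tau|\approx\sigma$.

In type (II) we replace $\mu_k$ by the comparable weight $h\sigma^{-1/2}$.

Now let $W$ denote one piece, and put $L=\sigma^3/h$. It suffices to prove the summable bound
$$\|W\|_{L^2\to L^q(y>0)}\lesssim h^{-\delta}(\sigma^c+L^{-c}).\tag{6.3}$$
Where $|y|\gg\sigma$, integration by parts in $H$ shows that the kernel is negligible. So we restrict to $|y|\lesssim\sigma$. In type (I′) we also restrict to $y\ge0$, where $\Psi_H\gtrsim\sigma^2$.

### 6.2. The short-range part

Let $U$ be a cube in $z$ with side $T\ge\sigma$ and centre $z_U$. Let $\theta^2$ be a lower bound for $|\tau|$ on the piece. We can take $\theta\approx\sigma$ in types (0) and (I), $\theta\approx\sigma^{1/2}$ in type (II), and $\theta\approx h^{1/3}$ in type (I′).

Absorb $\chi_2$ and the factor $e^{i\Phi|_{X=(0,z_U)}/h}$ into $f$. On $U$, the remaining phase has $\tau$-derivatives $O(T)$. Up to a negligible error, we may therefore replace $f\mu$ by its convolution $g$ with a reproducing Schwartz function of scale $h/T$ in $\tau$. By (6.1) and Schur's test, $\|g\|^2\lesssim(1+T/\theta)\|f\|^2$.

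Restoring the unimodular factor, we find that on $U$ the function $Wf$ is a constant multiple of $\mathcal FV$, where $\hat V=e^{i(H^3/3+H\tau)/h}\chi_1(H)g$. Hence
$$\|1_UW\|_{2\to2}^2\lesssim\sigma(1+T/\theta).\tag{6.4}$$
For $T\approx\sigma$, Lemma 5 also gives
$$\|1_UW\|_{2\to q}\lesssim h^{-\delta}\sigma^c.\tag{6.5}$$
Only type (I′) needs comment. There the $L^p$ bound loses $L^{1/6}$. However, the $H$-integral is $O(\sigma L^{-N})$, so the $L^\infty$ bound gains any power of $L$. Interpolation again gives (6.5).

### 6.3. Reduction of the long-range part to one cap

Decompose $WW^*$ by a Whitney decomposition in $(z,z')$, stopping at side $C\sigma$. Neighbouring cubes at the last scale are covered by (6.5). The other pairs $U,U'$ have side $T\ge C\sigma$ and are separated by a large fixed multiple of $T$. Each cube has $O(1)$ partners, so at each scale it suffices to estimate one pair.

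By (6.2), one of two alternatives holds for $\phi_0(z,\xi)-\phi_0(z',\xi)$ on $3U\times3U'$. Either its $\xi$-gradient has size $\gtrsim T$, and the kernel is negligible, or its $\xi$-Hessian is definite of size $T$. Assume the latter. Put
$$\Lambda_s=T^{2/s}\big(h^{-2/3}(hT)^{-d/2}\big)^{1-2/s},\qquad\text{so that}\qquad\Lambda_q=h^{-2\delta}T^{2\gamma}.$$
We will prove that, if the amplitude of $W$ is smoothly restricted to $|\xi-\xi_0|\lesssim\sigma$, then
$$\|1_{2U}WW^*1_{2U'}\|_{q'\to q}\lesssim h^{-2\delta}T^\gamma L^{-c}.\tag{6.6}$$

We first show that (6.6) implies (6.3), by an almost orthogonality argument in the spirit of [TVV]. Let $\rho=\sigma T^{-\gamma/(2d)}$. Since $T\ge\sigma\ge h^{1/3}$, we have $\rho^2T/h\ge h^{-c}$. Take a partition $\sum\chi_\nu^2(\xi)=1$ of scale $\rho$, with centres $\xi_\nu$. Splitting into $\sigma$-caps, (6.6) bounds $1_{2U}W\chi_\nu^2W^*1_{2U'}$ by a constant times
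$$\mathcal M=h^{-2\delta}T^{\gamma/2}L^{-c}.$$

Put $x_\nu(X)=\Phi_\xi(X,0,0,\xi_\nu)$. The phase in the kernel of $W\chi_\nu^2W^*$ has $\xi$-gradient $x_\nu(X)-x_\nu(X')+O(\rho T)$, and its higher derivatives are $O(T)$. So the kernel is negligible unless $|x_\nu(X)-x_\nu(X')|\lesssim\rho T$.

Also $W\chi_\nu=A_\nu W\chi_\nu$ up to a negligible error, where $A_\nu$ is a pseudodifferential cutoff in $x$ to frequencies within $C\rho$ of $\nabla_x\phi_0(z,\xi_\nu)$. Let $1_{\nu j}$ be the indicator of the set where $x_\nu$ lies in a fixed dilate of the $j$th cube of a $\rho T$-grid. For $F,G$ supported over $U,U'$, up to negligible errors,
$$|\langle WW^*G,F\rangle|\lesssim\mathcal M\sum_{\nu,j}\|1_{\nu j}A_\nu^*F\|_{q'}\|1_{\nu j}A_\nu^*G\|_{q'}.$$

Consider the bilinear map
$$(F,G)\mapsto(1_{\nu j}A_\nu^*F\otimes1_{\nu j}A_\nu^*G)_{\nu,j}.$$
It is bounded from $L^2\times L^2$ to $\ell^1L^2$, because the symbols of the $A_\nu$ have bounded overlap and $\rho\ge h^{1/3}$.

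It is also bounded from $L^1\times L^1$ to $\ell^1L^1$. Indeed, the kernel of $A_\nu$ decays at scale $h/\rho\le\rho T$. For point masses at $X,X'$, the norm is therefore at most
$$C\sum_\nu\big\langle|x_\nu(X)-x_\nu(X')|/(\rho T)\big\rangle^{-N}\lesssim1,$$
since the definite Hessian makes the points $x_\nu(X)-x_\nu(X')$ separated by $\gtrsim\rho T$.

Interpolation gives $\|1_UWW^*1_{U'}\|_{q'\to q}\lesssim\mathcal M$. Summing over dyadic $T$ proves (6.3).

### 6.4. A crude bound on one cap

From now on $|\xi-\xi_0|\lesssim\sigma$. Use $\nabla_\xi\phi_0(z,\xi_0)$ as the coordinate $x$. Put $r=\tau+\Phi_H(X,0,0,\xi_0)$, so that $\Psi_H=r+O(\sigma^2)$.

We use the following elementary bound. Suppose that $\psi$ has definite Hessian of size $T$ on a ball of radius $O(\sigma)$, and that $|\partial^\alpha\psi|\lesssim T\sigma^{2-|\alpha|}$ for $|\alpha|\ge2$. If $A$ is supported in the ball and $|\partial^\alpha A|\lesssim(T/h)^{|\alpha|/2}$, then
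$$\Big|\int e^{i\psi/h}A\,d\xi\Big|\lesssim(h/T)^{d/2}.\tag{6.7}$$
To see this, integrate by parts outside the ball of radius $(h/T)^{1/2}$ around a minimum of $|\nabla\psi|$.

Say that an operator has *size* $\mathfrak a$ if it has the form
$$Rf(X)=h^{-n/2}\int e^{i\Phi(X,0,\tau,\xi)/h}A(X,\tau,\xi)f\,d\mu\,d\xi,$$
where $A$ is measurable in $X$, is supported in $|y|,|\tau|,|\xi-\xi_0|\lesssim\sigma$, and satisfies
$$|(\sigma\partial_\xi)^\alpha A|\le\mathfrak a\,h^{1/3}\langle r/\sigma^2\rangle^{-2}\qquad(|\alpha|\le2n).$$
For operators of sizes $\mathfrak a,\mathfrak a'$ and $2\le s\le\infty$, we claim that
$$\|1_{3U}R\|_{2\to2}^2\lesssim\mathfrak a^2L^CT,\qquad\|1_{3U}RR'^*1_{3U'}\|_{s'\to s}\lesssim\mathfrak a\mathfrak a'L^C\Lambda_s.\tag{6.8}$$

For the first bound, apply Cauchy–Schwarz in $\tau$, using $\int\langle r/\sigma^2\rangle^{-2}d\mu\lesssim\sigma^2$. For fixed $t$ and $\tau$, use $r$ as a coordinate in place of $y$. For fixed $r$, the map $x\mapsto\Phi_\xi$ is bi-Lipschitz. By $TT^*$, integration by parts in $\xi$ and Schur's test, the $\xi$-integral has $L^2_\xi\to L^2_x$ norm $O(\mathfrak ah^{1/3+d/2}\langle r/\sigma^2\rangle^{-2})$. Integrating in $r$ and $t$ gives $\mathfrak a^2L^{4/3}T$.

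The second bound holds for $s=\infty$ by (6.7), and for the other $s$ by interpolation.

Integration by parts in $H$ where $|r|\gg\sigma^2$ shows that every $W$ has size $O(L^C)$. In type (I′) the size is $O(L^{-\infty})$. This proves (6.6) for types (0) and (I′).

In type (II), interpolate (6.4) with the case $s=\infty$ of (6.8). The resulting bound is
$$L^C\Lambda_q(\sigma/T+\sigma^{1/2})^{2/q}\lesssim h^{-2\delta}T^\gamma L^C\sigma^\gamma.$$
Since $\sigma=(hL)^{1/3}$, this proves (6.6) when $L\le h^{-\epsilon_1}$, for a small fixed $\epsilon_1>0$.

### 6.5. A common form for the remaining pieces

It remains to treat type (I), and type (II) with $L>h^{-\epsilon_1}$. Put $\kappa=(h/\sigma)^{1/2}=\sigma L^{-1/2}$. We show that, after a change of data $f\mapsto g$ preserving norms up to a constant, $W$ equals
$$Sg(X)=h^{-(n-1)/2}\int e^{i\phi(X,\omega)/h}\beta(X,\omega)g(\omega)\,dm(\omega_1)\,d\xi,\qquad\omega=(\omega_1,\xi),$$
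plus an error of size $O(L^{-\infty})$ or a negligible one. The following properties will hold.

**(a)** We have $m(J)\lesssim|J|$ for intervals with $|J|\ge\kappa$. Each $\beta(X,\cdot)$ is supported in a ball of radius $O(\sigma)$.

**(b)** There is a function $H(X,\omega)$ with $|\partial_{\omega_1}H|\approx1$. Both $\beta$ and $H/\sigma$ remain bounded under repeated application of $\sigma^2\partial_y$, $\sigma\partial_z$ and $\sigma\partial_\omega$.

**(c)** We have $\nabla_X\phi=\Gamma(X,H,\xi)$ and $\nabla_\xi\phi=\Phi_\xi(X,H,\tau(X,H,\xi),\xi)$.

In both cases we first insert $\chi(r/(C\sigma^2))$, which makes an error of size $O(L^{-\infty})$.

*Type (I).* Now $|y|\lesssim c_0\sigma$, so $|\Psi_{HH}|\approx\sigma$. Stationary phase in $H/\sigma$, with large parameter $L$, produces the factor $(h/\sigma)^{1/2}$. Take $\omega_1=\tau/\sigma$, $g=\sigma^{1/2}f$, and $dm=d\mu/\sigma$ on $|\tau|\ge\sigma^2/100$. Let $H$ be the critical point and $\phi$ the critical value. Then (a) follows from (6.1), (b) follows by differentiating $H^2+ye+\tau=0$, and (c) follows from stationarity.

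*Type (II).* Here the modes have a caustic, and we pass to the variable dual to $k$. This is a form of the Airy–Poisson summation used in [ILLP].

The Airy phase functions provide a smooth function $j$ on $-\tau\approx\sigma$ with
$$j(\tau_k)=h\sigma^{-1/2}k,\qquad|j'|\approx1,\qquad|j^{(i)}|\lesssim\sigma^{1-i}.$$
Put
$$g(\omega)=(h/\sigma)^{1/2}\sum_kf(\tau_k,\xi)e^{ik\omega_1/\sqrt\sigma},$$
and let $m$ be Lebesgue measure on the circle of length $2\pi\sqrt\sigma$. For smooth $A$ supported in $-\tau\approx\sigma$, Poisson summation gives
$$\int Af\,d\mu=\frac1{2\pi h^{1/2}}\int_{\mathbb R}\int A(\tau)e^{-i\omega_1j(\tau)/h}|j'(\tau)|\,d\tau\;g(\omega)\,d\omega_1.$$
The new phase is $\Psi-\omega_1j(\tau)$. Its $(H,\tau)$-integral is negligible unless $\omega_1j'=\Phi_\tau+O(\sigma)$. This confines $\omega_1$ to an interval of length $O(\sigma)$, much shorter than the period. It also forces $\omega_1=O(\varepsilon_0)$.

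In the variables $H/\sigma$ and $r/\sigma^2$, the phase divided by $\sigma^3$ has Hessian
$$\begin{pmatrix}O(1)&1+O(\sigma)\\1+O(\sigma)&O(\varepsilon_0)\end{pmatrix}.$$
This is invertible, so stationary phase produces the factor $h$. The critical point satisfies $\tau=\tau(X,H,\xi)$ and
$$H+\Phi_\tau-\omega_1j'(\tau(X,H,\xi))=0.$$
The left side has $H$-derivative $1+O(\varepsilon_0)$. Implicit differentiation gives (b), and stationarity gives (c).

In both types, (b) and (c) imply that $\partial_\xi^\alpha(\phi-\phi_0)=O(\sigma^{3-|\alpha|})$ for $|\alpha|\ge2$. Since $T\ge C\sigma$, (6.7) applies to $\phi(X,\omega)-\phi(X',\omega)$.

Now let $\sum\chi_\nu(\omega)=1$ be a smooth partition of scale $\kappa$. These are the thin windows. By (6.4) and (6.8), $\|1_{3U}S\|_{2\to2}^2\lesssim T$. We have $\sigma/h=h^{-2/3}L^{1/3}$ and $\kappa/h=h^{-2/3}L^{-1/6}$. So (a), (6.7) and interpolation with the $L^2$ bound give
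$$\|1_{3U}SS^*1_{3U'}\|_{1\to\infty}\lesssim L^{1/3}\Lambda_\infty,\tag{6.9}$$
$$\|1_{3U}S\chi_\nu\chi_{\nu'}S^*1_{3U'}\|_{p'\to p}\lesssim L^{-\frac1{3(n+1)}}\Lambda_p.\tag{6.10}$$

### 6.6. Recombining the windows

The next lemma is a variable-coefficient decoupling inequality of a known type [BHS, ILX]. We prove the version we need by the iteration of Pramanik and Seeger [PS].

**Lemma 7.** Let $\varphi(X,\omega)$ and $\beta(X,\omega)$ have bounded derivatives, where $X=(t,X')\in\mathbb R^n$ and $\omega\in\mathbb R^{n-1}$. Let $\beta$ have compact support, small in $X$. Suppose that near this support $|\det\varphi_{X'\omega}|\gtrsim1$, and that $\omega\mapsto\nabla_X\varphi$ has uniformly definite second fundamental form. Put $\mathcal Eg=\int e^{iL\varphi}\beta\,dg$. If the measures $g_\nu$ are supported in boundedly overlapping balls of radius $\approx L^{-1/2}$, then
$$\Big\|\sum\mathcal Eg_\nu\Big\|_p\lesssim_{\epsilon,N}L^\epsilon\Big(\sum\|\mathcal Eg_\nu\|_p^2\Big)^{1/2}+L^{-N}\sum\|g_\nu\|_1.$$

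*Proof.* Put $K=L^\epsilon$, and group the balls into nested cubes. We show that passing from a cube of side $\rho$ to its subcubes of side $\rho/K$ costs $O(K^\epsilon)$ whenever $K^3L^{-1/2}\le\rho\le K^{-2}$. There are $O(1/\epsilon)$ such steps. The initial and final scales cost $K^C$ by Cauchy–Schwarz, so the total is $L^{O(\epsilon)}$.

Let the cube have centre $0$. Remove the factor $e^{iL\varphi(X,0)}$, and use $\nabla_\omega\varphi(X,0)$ as the coordinate $X'$. The phase becomes $X'\cdot\omega+\psi(X,\omega)$, with $\psi=O(|\omega|^2)$.

Localize $X$ smoothly to a cube of side $K^{-2}$ centred at $X_0$. There the $X$-gradient of the phase is
$$\big(\psi_t(X_0,\omega)+O(\rho^2K^{-2}),\ \omega+O(\rho^2)\big).$$
The function $\psi_t(X_0,\cdot)$ is a definite quadratic form up to $O(\rho^3)$. Also $\rho^3\le(\rho/K)^2$ and $L(\rho/K)^2\ge K^4$.

Integrate by parts in $X$. Up to $O(L^{-\infty})$, each localized subcube piece has Fourier support in $L$ times an $O((\rho/K)^2)$-neighbourhood of the corresponding cap of a paraboloid. Apply (T2) after an affine rescaling, and sum over the $X$-cubes by Minkowski's inequality. ∎

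Cover the region over $2U$ by a grid of boxes $B$, with centres $X_B$, side $c\sigma$ in $t$, and side $c\sigma^2$ in $(y,x)$. Rescale $B$ and the corresponding $\omega$-ball to unit size. Put
$$\varphi=\sigma^{-3}\big(\phi(X,\omega)-\phi(X,\omega_B)-\phi(X_B,\omega)+\phi(X_B,\omega_B)\big),$$
where $\omega_B$ is a point of the $\omega$-support.

By our choice of $x$ in §6.4, $\partial_{H,\xi}\Gamma_t=0$ at $y=H=0$, $\xi=\xi_0$. Hence $\partial_{H,\xi}\Gamma_t=O(\sigma)$, while $\partial_{H,\xi}(\Gamma_y,\Gamma_x)$ is invertible. By (b) and (c), $\varphi$ has bounded derivatives and $|\det\varphi_{X'\omega}|\approx1$. Its gradient surface is the parabolic rescaling of a $\sigma$-cap of $\Gamma(X,\cdot)$. Thus Lemma 7 applies.

We need its error term in a form that sums over the boxes. Let $\chi_B(\omega)$ be a cutoff of scale $\sigma$, equal to $1$ on the $\omega$-support over $B$. Expand the measure $e^{i\phi(X_B,\omega)/h}\chi_Bg\,dm\,d\xi$ in a Fourier series in $\omega/\sigma$, with frequencies $j$ in a lattice. Apply Lemma 7 to the part with $|j|\le CL$. For $|j|>CL$, integrate by parts in $\omega$. Summing over the boxes gives
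$$\|Sg\|_{L^p(2U)}\lesssim L^\epsilon\Big(\sum_\nu\|S\chi_\nu g\|_{L^p(3U)}^2\Big)^{1/2}+L^{-N}\sum_j\langle j\rangle^{-N}\|R_jg\|_{L^p(3U)},\tag{6.11}$$
where, for $X\in B$,
$$R_jg(X)=h^{-(n-1)/2}\int e^{i\phi(X_B,\omega)/h-ij\cdot\omega/\sigma}\chi_Bg\,dm\,d\xi.$$

In type (II) the last term of (6.11) is negligible, since $L>h^{-\epsilon_1}$. In type (I), the $\sigma\partial_\xi$-derivatives of $\phi(X_B,\omega)-\Phi(X,0,\tau,\xi)$ are $O(\sigma^3)$ on $B$. So $R_j$ has size $O(L^C\langle j\rangle^{2n})$.

By duality, (6.11) says that every $F\in L^{p'}(2U)$ has a representation
$$S^*F=\sum_\nu\chi_\nu S^*F_\nu+L^{-N}\sum_j\langle j\rangle^{-N}R_j^*F_j'.$$
The functions on the right are supported over $3U$, with $(\sum\|F_\nu\|_{p'}^2)^{1/2}\lesssim L^\epsilon\|F\|_{p'}$ and $\|F_j'\|_{p'}\lesssim\|F\|_{p'}$.

Represent $S^*G$ in the same way for $G\in L^{p'}(2U')$, and take the inner product. In the product of the main terms only neighbouring $\nu,\nu'$ interact, and (6.10) applies. In each mixed term, write the main sum as $S^*F$ or $S^*G$ minus its error, and apply (6.8). We obtain
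$$\|1_{2U}SS^*1_{2U'}\|_{p'\to p}\lesssim L^{2\epsilon-\frac1{3(n+1)}}\Lambda_p.$$

Interpolate this with (6.9). We have $1/q=(1-\alpha)/p$ with $\alpha=\frac2{(n-1)(3n+2)}$. Apart from $O(\epsilon)$, the exponent of $L$ is
$$-\frac{1-\alpha}{3(n+1)}+\frac\alpha3=-\frac{n-2}{(n-1)(3n+2)}<0.$$
Hence $\|1_{2U}SS^*1_{2U'}\|_{q'\to q}\lesssim L^{-c}\Lambda_q$. The terms involving $W-S$ are covered by (6.8).

This proves (6.6), and with it Proposition 6, Proposition 3 and Theorem 1. ∎

## References

[BD] J. Bourgain, C. Demeter, The proof of the $\ell^2$ decoupling conjecture, *Ann. of Math.* 182 (2015).

[BHS] D. Beltran, J. Hickman, C. Sogge, Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds, *Anal. PDE* 13 (2020).

[C] J.-C. Cuenin, From spectral cluster to uniform resolvent estimates on compact manifolds, arXiv:2011.07254, Theorems 2.1 and 2.16.

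[G] D. Grieser, *$L^p$ bounds for eigenfunctions and spectral projections of the Laplacian near concave boundaries*, thesis, UCLA, 1992.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[ILLP] O. Ivanovici, R. Lascar, G. Lebeau, F. Planchon, Dispersion for the wave equation inside strictly convex domains II: the general case, *Ann. PDE* 9 (2023).

[ILX] A. Iosevich, B. Liu, Y. Xi, Microlocal decoupling inequalities and the distance problem on Riemannian manifolds, *Amer. J. Math.* 144 (2022).

[KST] H. Koch, H. Smith, D. Tataru, Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics, arXiv:1207.2417.

[KTZ] H. Koch, D. Tataru, M. Zworski, Semiclassical $L^p$ estimates, *Ann. Henri Poincaré* 8 (2007).

[M] R. Melrose, Equivalence of glancing hypersurfaces, *Invent. Math.* 37 (1976).

[O] F. Olver, *Asymptotics and Special Functions*, Academic Press, 1974, Chapter 11.

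[PS] M. Pramanik, A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, *Amer. J. Math.* 129 (2007).

[So] C. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, *J. Funct. Anal.* 77 (1988).

[SS1] H. Smith, C. Sogge, On the critical semilinear wave equation outside convex obstacles, *J. Amer. Math. Soc.* 8 (1995).

[SS2] H. Smith, C. Sogge, On the $L^p$ norm of spectral clusters for compact manifolds with boundary, *Acta Math.* 198 (2007), 107–153.

[SY] P. Shao, X. Yao, Uniform Sobolev resolvent estimates for the Laplace–Beltrami operator on compact manifolds, arXiv:1209.5689.

[TVV] T. Tao, A. Vargas, L. Vega, A bilinear approach to the restriction and Kakeya conjectures, *J. Amer. Math. Soc.* 11 (1998).

[Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
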